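\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\qedsymbol}{$\diamond$}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Id}{\mathrm{Id}}

\title{On Alexander modules and the minimal genus of locally flat surfaces in simply connected 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Lee and Wilczy\'nski computed the minimal genus of a locally flat surface with cyclic group in a given homology class of a closed simply connected 4-manifold. By Rokhlin's inequalities, their lower bound holds for all surfaces when the divisibility $d$ of the class is even or a prime power. In this article, we prove that it fails for every other $d$. For $d=15$, it already fails in the $K3$ surface. The defect can be arbitrarily large, and there are classes represented by a locally flat sphere, but by no sphere with cyclic group. Our surfaces have metabelian groups and cyclotomic Alexander modules.

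\ \\
MSC: 57K40 57K45 57N35 11E39

\ \\
Keywords: Minimal genus; Locally flat surface; Rokhlin inequality; Surgery; Alexander module; Equivariant intersection matrix; Hermitian form.
\end{abstract}
\newpage
\tableofcontents

\section{Introduction}

  \subsection{Short introduction}

The classical lower bounds for the genus of a surface in a given homology class of a simply connected 4-manifold are due to Rokhlin \cite{Rok} and to Hsiang and Szczarba \cite{HS}. They come from cyclic branched coverings whose degree is a prime power. When the complement of the surface has a cyclic fundamental group, the surface is called simple, and one can use the covering whose degree is the full divisibility $d$ of the class. Lee and Wilczy\'nski \cite{LW1,LW2} proved that the resulting bound is sharp for locally flat simple surfaces of positive genus, and they also treated spheres. See Hambleton and Kreck \cite{HK} for related results on simple spheres, and Pencovitch \cite{Pen} for simple surfaces with boundary.

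If $d$ is even or a prime power, the two bounds coincide, so nothing is lost by considering only simple surfaces. For the other values of $d$, the bound for simple surfaces is in general the larger one, and to our knowledge it has remained open whether all locally flat surfaces obey it. We will show that they do not, for each of these values of $d$. Thus the formula of Lee and Wilczy\'nski is not the answer to the topological minimal genus problem, and the prime power hypothesis in Rokhlin's inequality for odd divisors cannot be weakened.

The cyclotomic polynomial $\Phi_d$ satisfies $\Phi_d(1)=1$ when $d$ is not a prime power, so it may divide an Alexander polynomial. This is known to spoil the invariance of signatures under knot concordance \cite{CL}, and a similar phenomenon occurs for homology cobordisms of high-dimensional lens spaces \cite{CR}. Here the difficulty is to create such an Alexander module without paying for it in genus. As in \cite{LW1,HK,LW2}, we first construct the surface in a larger manifold, and then remove copies of $S^2\times S^2$ by Freedman's theorem. However, we have to find the hyperbolic planes over the ring of an infinite non abelian group.

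One step of our method has an analogue in Moussard's classification of the Alexander modules of knots in rational homology spheres. Extending a construction of Levine \cite{Lev}, she realizes hermitian matrices over $\Q[t,t^{-1}]$ as equivariant linking matrices \cite[Section 2.4]{Mou}. She first finds curves whose rational linking numbers are the coefficients of the matrix, and then adds up translates of these curves. We similarly add up translates of 2-spheres in the complement of a simple surface. This allows us to correct equivariant intersection matrices by arbitrary terms in an ideal of finite corank. What remains is a problem over the cyclotomic integers, which is solved by algebraic number theory.

  \subsection{Statement of the results}

Manifolds are topological and oriented. By a \emph{surface} in a 4-manifold, we mean a closed, connected, oriented, locally flat submanifold of dimension 2. Its \emph{group} is the fundamental group of its complement, and the surface is \emph{simple} if this group is cyclic. Its \emph{Alexander module} is the abelianized commutator subgroup of its group, on which $t$ acts as the conjugation by a meridian.

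Let $X$ be a closed simply connected 4-manifold. We write $b_2=b^++b^-$ and $\sigma=b^+-b^-$ for the rank and the signature of its intersection form. A non-zero class $x\in H_2(X;\Z)$ can be written $x=dy$, with $y$ primitive and $d\geq 1$. The integer $d$ is the \emph{divisibility} of $x$. The complement of a surface representing $x$ has first homology group $\Z/d\Z$. The class $x$ is \emph{ordinary} if it is not characteristic. Set
$$G(x)=\frac12\Big(\max_{0\leq j<d}\big|\sigma-2j(d-j)\,y^2\big|-b_2\Big).$$
Here is what was known.

\begin{theorem}[Rokhlin \cite{Rok}, Lee--Wilczy\'nski \cite{LW1,LW2}] \label{thLW}
\
\begin{enumerate}
 \item A surface representing $x$ has genus at least $G(x)$ if it is simple, or if $d$ is even, or if $d$ is a prime power.
 \item Let $g\geq G(x)$ be an integer. Suppose that $g\geq1$, or that $g=0$, $d$ is odd and $x$ is ordinary. Then $x$ is represented by a simple surface of genus $g$.
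\end{enumerate}
\end{theorem}

We count $1$ as a prime power. Our main result shows that the list of divisibilities in (1.) is complete.

\begin{theorem} \label{thmain}
For an integer $d\geq1$, the following conditions are equivalent.
\begin{enumerate}
 \item In every closed simply connected 4-manifold, every surface whose class $x$ has divisibility $d$ has genus at least $G(x)$.
 \item In every closed simply connected 4-manifold, every class $x$ of divisibility $d$ represented by a sphere satisfies $G(x)\leq0$.
 \item The integer $d$ is even or is a prime power.
\end{enumerate}
\end{theorem}

The counterexamples are not isolated. In a sufficiently indefinite manifold, the construction applies to all the classes of divisibility $d$ with large square. We denote Euler's function by $\varphi$.

\begin{theorem} \label{threal}
Let $d$ be odd and not a prime power, and let $h\geq1$. There is a constant $c(d,h)>0$ with the following property. Let $X$ be a closed simply connected 4-manifold, and suppose one of these two conditions holds:
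\begin{itemize}
 \item $h=1$, $\min(b^+,b^-)\geq3$ and $b_2\geq\varphi(d)+7$,
 \item $\min(b^+,b^-)\geq\frac12h^2\varphi(d)+4$.
\end{itemize}
Let $x=dy$, with $y$ primitive and $|y^2|\geq c(d,h)$. Let $g\geq G(x)-h$ be an integer, with $g\geq1$, or with $g=0$ and $x$ ordinary. Then $x$ is represented by a surface of genus $g$ whose Alexander module is $\A=\big(\Z[t,t^{-1}]/(\Phi_d)\big)^h$ and whose group is $\A\rtimes\Z/d\Z$.
\end{theorem}

\begin{corollary} \label{corK3}
Let $y$ be a primitive class in the $K3$ surface, with $y^2$ positive and large enough. The minimal genus of a simple surface representing $15y$ is $56y^2-3$, but $15y$ is represented by a surface of genus $56y^2-4$.
\end{corollary}

\begin{corollary} \label{corsphere}
Let $d$ be odd and not a prime power, and let $h\geq1$. In some connected sum of copies of $S^2\times S^2$, there is a class of divisibility $d$ which is represented by a sphere, and for which the minimal genus of a simple surface is $h$.
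\end{corollary}

We do not compute $c(d,h)$, nor the exact minimal genus in Corollary \ref{corK3}. Our construction says nothing about $\CC P^2$; see the final remark.

  \subsection{Plan of the article}

Section 2 is algebraic. We study the group $\A\rtimes\Z/d\Z$ and its ring in Section 2.1, and we realize hermitian matrices over this ring in Section 2.2. Section 2.3 contains the number theory. In Section 2.4, we deduce a criterion for the existence of hyperbolic planes.

Section 3 provides the two hermitian modules to which this criterion is applied. The first one comes from a simple surface (Section 3.1), and the second one from a closed 4-manifold which carries the Alexander module (Section 3.2). Theorem \ref{threal} is proved in Section 3.3, and the other statements in Section 3.4.

\section{Hermitian forms over a metabelian group ring}

  \subsection{The group and its ring} \label{secgroup}

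Until the end of Section 3.3, we fix an odd integer $d$ which is not a prime power, and an integer $h\geq1$. Let $C$ be the cyclic group of order $d$ generated by $t$. Let $\OO=\Z[t]/(\Phi_d)$, and let $\zeta$ be the class of $t$ in $\OO$. Set
$$\A=\OO^h,\qquad \pi=\A\rtimes C,\qquad \Lambda=\Z[C],\qquad R=\Z[\pi],$$
where $t$ acts on $\A$ by multiplication by $\zeta$. Set also
$$m=\tfrac12h^2\varphi(d),\qquad \omega=\exp\Big(\frac{2i\pi}{d}\cdot\frac{d-1}{2}\Big).$$
The number $\omega$ is a primitive $d$-th root of unity.

Recall that $1-\xi$ is a unit if $\xi$ is a root of unity whose order has two distinct prime divisors. Hence $1-\zeta$ and $\zeta-\zeta^{-1}$ are units of $\OO$. The element $\kappa=(1-\zeta)^{-1}$ satisfies $\kappa+\bar\kappa=1$.

Since $(1-\zeta)\A=\A$, the commutator subgroup of $\pi$ is $\A$, and $\pi$ is normally generated by $t$. So the augmentation ideal of $R$ is $I=R(1-t)R$. The group $\pi$ is polycyclic and has no element of order 2. The ring $R$ is noetherian, as it is a finitely generated $\Z[\A]$-module. It carries the involution given by $\bar g=g^{-1}$ for $g\in\pi$. We write $D^*$ for the conjugate transpose of a matrix $D$.

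\begin{lemma} \label{lemmaH2}
The group $H_2(\pi;\Z)$ is free abelian of rank $m$.
\end{lemma}
\begin{proof}
The element $1-t$ acts on $H_*(C;\A)$ both as zero and as an automorphism, so these groups vanish. Moreover $H_2(C;\Z)=0$ and the extension is split. The Hochschild--Serre spectral sequence thus identifies $H_2(\pi;\Z)$ with the group of coinvariants $(\bigwedge^2\A)_C$.

View the elements of $\A$ as columns. The map $a\otimes b\mapsto ab^*$ identifies $(\A\otimes_\Z\A)_C$ with the group of $h\times h$ matrices over $\OO$. We have to divide by the subgroup generated by the $aa^*$. This subgroup contains the $ab^*+ba^*$, hence all the $Y+Y^*$, hence every hermitian matrix $Y=\kappa Y+(\kappa Y)^*$. So it is the group of hermitian matrices, and the quotient is torsion-free of rank $m$.
\end{proof}

Let $\rho:R\to\OO$ be the ring morphism which sends $t$ to $\zeta$ and the elements of $\A$ to $1$. Set $\nn=I\cap\ker\rho$. The ring $R/\nn$ embeds in $\Z\times\OO$, so it is torsion-free.

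Call $e$ a \emph{proper divisor} if $e$ divides $d$ and $1<e<d$. For such an $e$, let $\varepsilon_e\in\Q[C]$ be the idempotent which takes the value $1$ at the roots of unity of order $e$, and $0$ at the other $d$-th roots of unity. We have $\bar\varepsilon_e=\varepsilon_e$ and $d\varepsilon_e\in\Lambda$. Set
$$\eta_e=2d^3(1-t)\varepsilon_e,\qquad J=\sum_e R\,\eta_eR,$$
where $e$ runs over the proper divisors.

\begin{lemma} \label{lemmanil}
There are integers $M_0,\nu\geq1$ such that $M_0\,\nn^\nu\subset J$.
\end{lemma}
\begin{proof}
The ideal $J\otimes\CC$ of $\CC[\pi]$ is generated by the $\varepsilon_e$. Let $\mathcal B$ be the quotient algebra.

We first show that, in any $\mathcal B$-module, a common eigenvector for $\A$ has trivial character. Suppose that a character $\psi\neq1$ of $\A$ occurs. Let $C_\psi$ be its stabilizer in $C$, and let $q$ be the order of $C_\psi$. The character $\psi$ is trivial on $(1-\zeta^{d/q})\A$, so $1-\zeta^{d/q}$ is not a unit. Thus $q$ is a power, possibly equal to $1$, of a prime divisor $p$ of $d$. In the eigenspace of $\psi$, choose an eigenvector for $C_\psi$, with character $\theta$. Its translates by representatives of $C/C_\psi$ lie in distinct eigenspaces for $\A$. Hence they span the representation of $C$ induced by $\theta$, which contains all the extensions of $\theta$ to $C$. The order of one of these extensions is a proper divisor. Indeed, if $\theta\neq1$, there is an extension whose order is a power of $p$, and if $\theta=1$, there is one whose order is a prime different from $p$. This is impossible, because the $\varepsilon_e$ act as zero.

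Now $\mathcal B$ is a finitely generated module over the ring of invariants $\CC[\A]^C$, which is central and of finite type. If $\mathfrak m$ is a maximal ideal in its support, then $\mathcal B/\mathfrak m\mathcal B$ is non-zero and finite dimensional, so it contains an eigenvector for $\A$. Hence $\mathfrak m$ is the ideal defined by the trivial character. The support of $\mathcal B$ being a single point, $\mathcal B$ is finite dimensional. The first step then shows that $\A$ acts unipotently on $\mathcal B$.

Let $\mathfrak a$ be the kernel of $\CC[\pi]\to\CC[C]$. Since $\A$ is normal, $\mathfrak a^\nu$ is generated by the $\nu$-th power of the augmentation ideal of $\CC[\A]$. So $\mathfrak a^\nu\subset J\otimes\CC$ for some $\nu$. As $\nn\otimes\CC=\mathfrak a+J\otimes\CC$, the image of $\nn^\nu$ in $R/J$ is a torsion group. It is a finitely generated $R$-module, so some integer $M_0$ annihilates it.
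\end{proof}

  \subsection{Realization of equivariant intersection matrices} \label{secreal}

A \emph{hermitian module} over $R$, $\Lambda$ or $\OO$ is a finitely generated left module with a hermitian form $\lambda$, linear in the first variable and possibly degenerate. We write a finite family $v=(v_i)$ of vectors as a column, and we denote by $\lambda(v,w)$ the matrix $(\lambda(v_i,w_j))$. Thus $\lambda(Pv,Qw)=P\lambda(v,w)Q^*$.

For the rest of Section 2, fix $r\geq1$, and set
$$H=\begin{pmatrix}0&\Id_r\\ \Id_r&0\end{pmatrix}.$$
Note that $H^2=\Id$. A family $v$ of $2r$ vectors is \emph{hyperbolic} if $\lambda(v,v)=H$.

A $d$-th root of unity $\xi$ defines a morphism $R\to\CC$, sending $t$ to $\xi$ and the elements of $\A$ to $1$. We denote the corresponding module by $\CC_\xi$. If $P$ is a hermitian module over $R$ or $\Lambda$, then $\CC_\xi\otimes P$ is a complex hermitian space. Its positive and negative indices of inertia are denoted by $\ind^+_\xi(P)$ and $\ind^-_\xi(P)$. They do not change if $\xi$ is replaced by $\bar\xi$.

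The next definition lists the properties of the complement of a simple surface that we will use.

\begin{definition} \label{deflarge}
A hermitian $\Lambda$-module $L$, free as an abelian group, is \emph{$n$-large} if it satisfies the following conditions.
\begin{itemize}
 \item[(a)] For each $\Lambda$-linear map $f:L\to\Lambda$, there is $b\in L$ such that $\lambda(z,b)=(1-t)f(z)$ for all $z\in L$.
 \item[(b)] For each integer $M\geq1$, there are $x_1,\dots,x_n\in L$ and $\Lambda$-linear maps $f_1,\dots,f_n:L\to\Lambda$ such that $f_j(x_i)\equiv\delta_{ij}\bmod M$.
 \item[(c)] We have $\ind^-_\xi(L)\geq n$ for $\xi\neq1$, and $\ind^+_\xi(L)\geq n$ for $\xi\neq1,\omega,\bar\omega$.
\end{itemize}
\end{definition}

The form of $L$ is allowed to be negative definite at $\omega$. We extend it to $R\otimes_\Lambda L$. The aim of this subsection is the following statement.

\begin{proposition} \label{propreal}
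For each $u\geq0$, there is an integer $n$, depending only on $d,h,r,u$, with the following property. Let $L$ be $n$-large, let $U\subset L$ be a submodule generated by $u$ elements, and let $D$ be a $2r\times2r$ matrix with coefficients in $J$. Then there is a family $z$ in $R\otimes_\Lambda L$, orthogonal to $U$, such that $\lambda(z,z)=D+D^*$.
\end{proposition}
\begin{proof}
We start with an algebraic analogue of the construction of Levine and Moussard.

\begin{lemma} \label{lemmatranslates}
Let $\eta\in\Lambda$ and $K=R\eta R$. There are an integer $s$ and a $2r\times s$ matrix $B$ over $R$ with the following property. For each two-sided ideal $\mathfrak b$ of $R$, each $2r\times2r$ matrix with coefficients in $\mathfrak bK$ can be written $Q\eta B^*$, where $Q$ has coefficients in $\mathfrak b$.
\end{lemma}
\begin{proof}
The left ideal $K$ is generated by the $\eta g^{-1}$, for $g\in\pi$. Since $R$ is noetherian, finitely many elements $g_1,\dots,g_l$ suffice, and then $\mathfrak bK=\sum_j\mathfrak b\,\eta g_j^{-1}$. Take $s=2rl$, index the columns by the pairs $(k,j)$, and set $B_{i,(k,j)}=\delta_{ik}g_j$. Then $(Q\eta B^*)_{ik}=\sum_jQ_{i,(k,j)}\,\eta g_j^{-1}$, and these coefficients can be prescribed independently.
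\end{proof}

Fix a proper divisor $e$. Write $\varepsilon=\varepsilon_e$ and $\eta=\eta_e$, and let $s$ and $B$ be given by the lemma. We look for two families $a$ and $b$ of $s$ vectors of $L$, orthogonal to $U$, such that
\begin{equation} \label{eqab}
\lambda(a,a)=0,\qquad \lambda(a,b)=\eta\,\Id,\qquad \lambda(b,b)\equiv0\bmod2\eta\Lambda.
\end{equation}

The ring $\varepsilon\Lambda$ is the ring of integers of the $e$-th cyclotomic field, and $\varepsilon L\subset L\otimes\Q$ is a projective module over it. Write $\varepsilon L=U'\oplus L'$, where $U'$ is the saturation of $\varepsilon U$. The vectors of $L'\otimes\Q$ which are orthogonal to $U$ form a subspace of codimension at most $2u$ in $\varepsilon L\otimes\Q$. By (c), both indices of this subspace are at least $n-2u$ at every infinite place. Over a cyclotomic field, a hermitian space of dimension at least 3 which is indefinite at all infinite places is isotropic, by the Hasse--Minkowski theorem applied to the quadratic form $\lambda(z,z)$. Hence our subspace contains a totally isotropic subspace of dimension $n-2u-1$. The intersection of the latter with $L'$ is a direct summand of $L'$, and by Steinitz's theorem it has a free direct summand of rank $n-2u-2$.

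Suppose $n\geq2u+2+s$. We get vectors $a'_1,\dots,a'_s$ in $\varepsilon L$, orthogonal to $U$, with $\lambda(a',a')=0$, and linear maps $f'_j:\varepsilon L\to\varepsilon\Lambda$, vanishing on $\varepsilon U$, with $f'_j(a'_i)=\delta_{ij}\varepsilon$. Set $a_i=da'_i\in L$. The map $z\mapsto df'_j(\varepsilon z)$ sends $L$ to $\Lambda$. Apply (a) to this map, and multiply the resulting vector by $2d$. This gives $b_j\in 2dL$ such that
$$\lambda(z,b_j)=2d^2(1-t)f'_j(\varepsilon z)\quad\textrm{for all }z\in L.$$
So $b_j$ is orthogonal to $U$. Taking $z=a_i$, and then $z=b_i\in2dL$, we obtain (\ref{eqab}).

Now write $D=\sum_eD_e$, where $D_e$ has coefficients in $R\eta_eR$. By Lemma \ref{lemmatranslates}, there is $Q$ such that $Q\eta B^*=D_e-\frac12B\lambda(b,b)B^*$. The family $z_e=Qa+Bb$ satisfies
$$\lambda(z_e,z_e)=Q\eta B^*+(Q\eta B^*)^*+B\lambda(b,b)B^*=D_e+D_e^*.$$
The products of the $a_i$ and the $b_i$ with the vectors of $L$ lie in $\varepsilon_e\Q[C]$. So the families associated with distinct proper divisors are orthogonal, and $z=\sum_ez_e$ is the required family.
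\end{proof}

  \subsection{Approximation over the cyclotomic integers}

\begin{lemma} \label{lemmaapprox}
Let $P$ be a hermitian $\OO$-module such that:
\begin{itemize}
 \item for each embedding of $\OO$ in $\CC$, both indices of $P$ are at least $r$,
 \item for each prime number $p$, there are families $x$ and $x'$ of $2r+1$ vectors such that $\lambda(x,x')\equiv\Id\bmod p$.
\end{itemize}
Let $M\geq1$, and let $v$ be a family such that $\lambda(v,v)\equiv H\bmod M$. Then there is a family $w$ in $P$ such that $v+Mw$ is hyperbolic.
\end{lemma}
\begin{proof}
Dividing by the radical, we may suppose that $P$ is a lattice in a non degenerate hermitian space $V$ over $\Q(\zeta)$. The second condition gives $\dim V>2r$. Let $\OO_0=\Z[\zeta+\zeta^{-1}]$. Since $\zeta-\zeta^{-1}$ is a unit, $\OO$ is unramified over $\OO_0$.

Let $\pp$ be a maximal ideal of $\OO_0$. We first show that the completion $P_\pp$ contains a hyperbolic family $v_\pp\in v+MP_\pp^{2r}$. If $M\in\pp$, start from $v'=v$. If $M\notin\pp$, the congruence is no restriction, and we start from any $v'$ such that $\lambda(v',v')\equiv H\bmod\pp$. Such a $v'$ exists, because the form has rank more than $2r$ modulo $\pp$, and because non degenerate hermitian forms over a separable quadratic algebra over a finite field are classified by their rank. Write $\lambda(v',v')=H+E$, and replace $v'$ by $(\Id-\kappa EH)v'$. As $\kappa+\bar\kappa=1$, the new error term has only terms of degree at least 2 in $E$. The iteration therefore converges to a suitable $v_\pp$.

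By Landherr's local-global principle \cite[Chapter 10]{Sch}, $V$ contains a hyperbolic family $v_0$. By Witt's theorem, $v_\pp$ is the image of $v_0$ by an isometry of $V_\pp$. Since $\dim V>2r$, this isometry can be chosen of determinant $1$. For almost all $\pp$, the family $v_0$ already lies in $v+MP_\pp^{2r}$. Hence the elements $(g_\pp)$ of the finite adelic group of $SU(V)$ such that $g_\pp v_0\in v+MP_\pp^{2r}$ for all $\pp$ form a non empty open set.

The algebraic group $SU(V)$ is simply connected, absolutely almost simple, and non compact at the infinite places. The strong approximation theorem \cite[Theorem 7.12]{PR} states that its rational points are then dense in its finite adelic group. If $g$ is a rational point in the above open set, then $gv_0$ is hyperbolic and lies in $v+MP^{2r}$.
\end{proof}

  \subsection{Construction of hyperbolic families}

\begin{proposition} \label{prophyp}
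There is an integer $n$, depending only on $d,h,r$, with the following property. Let $L$ be an $n$-large $\Lambda$-module, and let $F$ be a hermitian $R$-module. Let $P$ be the orthogonal sum $(R\otimes_\Lambda L)\oplus F$. Suppose that:
\begin{enumerate}
 \item $\ind^+_\omega(F)\geq r$,
 \item there is a family $v$ in $L\oplus F$ such that $\lambda(v,v)\equiv H\bmod I$.
\end{enumerate}
Then $P$ contains a hyperbolic family.
\end{proposition}
\begin{proof}
Let $M_0$ and $\nu$ be given by Lemma \ref{lemmanil}, and set $M=4M_0$. Let $s$ and $B$ be given by Lemma \ref{lemmatranslates} for $\eta=1-t$, so that $K=I$. We improve $v$ in four steps. In each of them, the condition imposed on $n$ depends only on $d,h,r$.

Note that any hermitian matrix with coefficients in $I$ can be written $D+D^*$, where $D$ has coefficients in $I$. Indeed, since $\pi$ has no element of order 2, a symmetric element of $I$ is an integral combination of elements $g+g^{-1}-2$.

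\paragraph{First step.} We make the family hyperbolic modulo $M$.

Take $x_1,\dots,x_n$ and $f_1,\dots,f_n$ as in (b). Color each index $i$ by the classes of $\lambda(x_i,x_i)$ and of the $\lambda(x_i,v_k)$ in the finite ring $\Lambda/M\Lambda$. Color each pair $i<j$ by the class of $\lambda(x_i,x_j)$. By Ramsey's theorem, if $n$ is large enough, there are $2Ms$ indices which all have the same color, and whose pairs all have the same color. Renumber them from $1$ to $2Ms$, in increasing order. Modulo $M$, the vectors $x_{2i-1}-x_{2i}$ are pairwise orthogonal, are orthogonal to $v$, and have the same square. Add them in $s$ groups of $M$ to get a family $a$. In each group, choose one term $x_{2i-1}$, and apply (a) to $f_{2i-1}$. This gives a family $b$ such that
$$\lambda(a,a)\equiv0,\qquad\lambda(a,v)\equiv0,\qquad\lambda(a,b)\equiv(1-t)\Id\pmod M.$$
Moreover, the products of the $b_j$ with all the vectors of $P$ lie in $I$.

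Thus the family $v'=v+Bb$ satisfies $\lambda(v',v')=H+D+D^*$ and $\lambda(v,v')=H+D'$, where $D$ and $D'$ have coefficients in $I$. We can also write $\lambda(v,v)=Y+Y^*$ for a matrix $Y$ over $R$. Set $v''=v'-DHv$. Expanding, we get
$$\lambda(v'',v'')=H+D''+D''^*,\qquad D''=DHYHD^*-DHD'.$$
The coefficients of $D''$ lie in $I^2$. By Lemma \ref{lemmatranslates}, we have $-D''=Q(1-t)B^*$, where $Q$ has coefficients in $I$. Set $v^{(1)}=v''+Qa$. Since $v''=(\Id-DH)v+Bb$, we have $\lambda(a,v'')\equiv(1-t)B^*\bmod M$. Hence $\lambda(v^{(1)},v^{(1)})$ is congruent to $H$ modulo $M$. It is also congruent to $H$ modulo $I$.

\paragraph{Second step.} We make the family hyperbolic over $\OO$.

The module $\OO\otimes_RP$, defined by means of $\rho$, satisfies the hypotheses of Lemma \ref{lemmaapprox} if $n>2r$. The first one follows from (c) and Condition (1.). The second one follows from (a) and (b), because $1-\zeta$ is a unit. For the same reason, $(1-t)(L\oplus F)$ maps onto $\OO\otimes_RP$. So there is a family $w$ in $(1-t)(L\oplus F)$ such that $v^{(2)}=v^{(1)}+Mw$ becomes hyperbolic over $\OO$. The congruences modulo $M$ and modulo $I$ still hold. The coefficients of $\lambda(v^{(2)},v^{(2)})-H$ thus lie in $MR\cap\nn$. This ideal equals $M\nn$, since $R/\nn$ is torsion-free.

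\paragraph{Third step.} We push the error term into $J$.

If $\lambda(z,z)=H+4E$, then $E$ is hermitian, and the family $z'=(\Id-2EH)z$ satisfies
$$\lambda(z',z')=H+4\,(4EHEHE-3EHE).$$
For $z=v^{(2)}$, the coefficients of $E$ lie in $M_0\nn$. After $j$ such operations, they lie in $(M_0\nn)^{2^j}$, which is contained in $J$ as soon as $2^j\geq\nu$. We get a family $v^{(3)}$ such that $\lambda(v^{(3)},v^{(3)})=H+4E$, where $E$ is hermitian with coefficients in $J$.

\paragraph{Fourth step.} We cancel the error term.

Let $U\subset L$ be generated by $a$, $b$, and the components in $L$ of $v$ and $w$. It has $u=2s+4r$ generators, and $v^{(3)}$ lies in $(R\otimes_\Lambda U)\oplus F$. If $n$ is large enough, Proposition \ref{propreal}, applied to the matrix $-2E$, gives a family $z$ orthogonal to $v^{(3)}$ such that $\lambda(z,z)=-4E$. Then $v^{(3)}+z$ is hyperbolic.
\end{proof}

\section{Surfaces of small genus}

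  \subsection{The hermitian module of a simple surface} \label{secsimple}

A surface in a 4-manifold has a normal vector bundle \cite[Section 9.3]{FQ}. Its \emph{exterior} is the complement of an open tubular neighborhood.

\begin{lemma} \label{lemmasimple}
Let $\Sigma$ be a simple surface in a closed simply connected 4-manifold $X_1$, representing $dy$, with $y$ primitive and $y^2>0$. Let $W$ be its exterior, and identify $\pi_1(W)$ with $C$ by sending a meridian to $t$. Then $L=\pi_2(W)$, with its equivariant intersection form, is $y^2$-large. Its image in $H_2(X_1;\Z)$ is $y^\perp$.
\end{lemma}
\begin{proof}
Let $g$ be the genus of $\Sigma$, so that $\chi(W)=b_2(X_1)+2g$. Let $\tilde W$ be the universal covering of $W$. We have $L=H_2(\tilde W;\Z)$. Since the pair $(W,\partial W)$ is 1-connected, Poincar\'e duality shows that the cohomology of $W$ vanishes in degrees at least 3, for all local coefficients. So the chain complex of $\tilde W$ is equivalent to a complex $P_2\to P_1\to P_0$ of finitely generated stably free $\Lambda$-modules. In particular, $L$ is a free abelian group of finite rank. Recall that taking the coefficient of $1$ identifies $\mathrm{Hom}_\Lambda(L,\Lambda)$ with $\mathrm{Hom}_\Z(L,\Z)$, and $\mathrm{Hom}_\Lambda(L,\Lambda/M\Lambda)$ with $\mathrm{Hom}_\Z(L,\Z/M\Z)$.

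We begin with (a). By duality, a linear map $f:L\to\Lambda$ is the equivariant intersection with a class $\beta\in H_2(\tilde W,\partial\tilde W;\Z)$. The manifold $\partial\tilde W$ is a circle bundle over $\Sigma$, on which $t$ acts by rotating the fibers. So $t$ acts trivially on $H_1(\partial\tilde W;\Z)$, and $(1-t^{-1})\beta$ comes from an element $b$ of $L$. This is the required element.

Now consider (c). For $\xi=\exp(2i\pi j/d)$ with $0<j<d$, the boundary $\partial W$ is acyclic with coefficients in $\CC_\xi$, and $W$ has homology only in degree 2. So the form on $\CC_\xi\otimes L$ is non degenerate of rank $\chi(W)$. Its signature is $\sigma(X_1)-2j(d-j)y^2$, by Rokhlin's computation \cite{Rok}, which holds for locally flat surfaces (see \cite{LW1,LW2}). Hence
$$\ind^\pm_\xi(L)=b^\pm(X_1)+g\mp j(d-j)y^2.$$
The negative index is at least $2y^2$. The positive index is non negative for $j=\frac{d\pm1}2$, that is at $\omega$ and $\bar\omega$. For the other $j$, we have $j(d-j)\leq\frac{d^2-1}4-2$, so the positive index is at least $2y^2$. This proves (c), and also that $\chi(W)-1\geq y^2$.

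For (b), let $I_C$ be the augmentation ideal of $\Lambda$. Schanuel's lemma, applied to the exact sequences
$$0\to L\to P_2\to P_1\to P_0\to\Z\to0,\qquad 0\to I_C\to\Lambda\to\Lambda\to\Lambda\to\Z\to0,$$
gives $L\oplus\Lambda^l\cong I_C\oplus\Lambda^{l+\chi(W)-1}$ for some $l$. Modulo $M$, these modules are finite, so the Krull--Schmidt theorem allows us to cancel. Thus $L/ML$ has a free direct summand of rank $\chi(W)-1$ over $\Lambda/M\Lambda$. Its coordinate maps lift to $\mathrm{Hom}_\Lambda(L,\Lambda)$, by the identifications recalled above.

Finally, $L$ maps onto $H_2(W;\Z)$ because $H_2(C;\Z)=0$, and the image of $H_2(W;\Z)$ in $H_2(X_1;\Z)$ is $y^\perp$ by the exact sequence of the pair $(X_1,W)$.
\end{proof}

  \subsection{A closed manifold carrying the Alexander module}

A closed 4-manifold with fundamental group $\pi$ has extra homology with coefficients in $\CC_\omega$. However, only spherical classes can be used for surgery. We choose the fundamental class so that no positive direction is lost in passing to them. Here a \emph{lattice} is a free abelian group $S$ of finite rank with a non degenerate symmetric integral form. We write $\ell(S)$ for the minimal number of generators of its discriminant group.

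\begin{proposition} \label{propZ}
Let $(s_+,s_-)=(m-1,1)$. If $h=1$, we also allow $(s_+,s_-)=(1,m-1)$. There is a closed connected smooth spin 4-manifold $Z$, with $\pi_1(Z)=\pi$, $\sigma(Z)=0$ and $b_2(Z)=2k$ for some $k$, such that:
\begin{enumerate}
 \item $\ind^+_\omega(\pi_2(Z))=k+h+1$,
 \item the image $T$ of $\pi_2(Z)$ in $H_2(Z;\Z)/torsion$ is a lattice with indices $(k-s_+,k-s_-)$, and $\ell(T)\leq m$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E_\xi$ be the space of complex valued alternating 2-forms on $\A$ on which $t$ acts by $\xi$. An element $c\in\bigwedge^4(\A\otimes\RR)$ defines a hermitian form $q_c(\alpha,\beta)=\langle\alpha\wedge\bar\beta,c\rangle$ on the 2-forms.

\begin{lemma} \label{lemmaclass}
There is $c\in\bigwedge^4\A$ such that $q_c$ is negative definite on $E_\omega$ and on $E_{\bar\omega}$, and is non degenerate on $E_1$ with indices $(s_+,s_-)$.
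\end{lemma}
\begin{proof}
These conditions define an open cone, so it suffices to find a real $c$. The spaces $E_\omega$ and $E_{\bar\omega}$ are conjugate, so we only treat the first one.

For $u$ prime to $d$, with $0<u<d$, and for $1\leq i\leq h$, let $z_{u,i}:\A\to\CC$ be the $i$-th coordinate followed by the embedding $\zeta\mapsto\omega^u$. Then $t$ acts on $z_{u,i}$ by $\omega^u$, and $\bar z_{u,i}=z_{d-u,i}$. The space $E_\omega$ is spanned by the $z_{u,i}\wedge z_{u',j}$ with $u+u'=d+1$. The space $E_1$ is spanned by those with $u+u'=d$, and has dimension $m$.

Choose a set $\Theta$ containing exactly one element of each pair $\{u,d-u\}$. The $z_{u,i}$ with $u\in\Theta$ are complex coordinates on $\A\otimes\RR$. Rename them $z_a=x_a+iy_a$, and set
$$c_\Theta=\sum_{a<b}\partial_{x_a}\wedge\partial_{y_a}\wedge\partial_{x_b}\wedge\partial_{y_b}.$$
For the associated form, the vectors $z_a\wedge z_b$ and $\bar z_a\wedge\bar z_b$, with $a<b$, have square $4$. The vectors $z_a\wedge\bar z_b$, with $a\neq b$, have square $-4$. All of them are orthogonal to each other and to the $x_a\wedge y_a$. The matrix of the form on the $x_a\wedge y_a$ has coefficients $0$ on the diagonal and $1$ elsewhere, so it has one positive eigenvalue and the others are negative. Since $E_1$ is spanned by all the $x_a\wedge y_a$ and some of the $z_a\wedge\bar z_b$, its indices are $(1,m-1)$.

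Let $\Theta$ be the set of odd $u$. If $u+u'=d+1$, then $u$ and $u'$ have the same parity. So $E_\omega$ is spanned by vectors $z_a\wedge z_b$ and $\bar z_a\wedge\bar z_b$. Thus $c=-c_\Theta$ is suitable for $(s_+,s_-)=(m-1,1)$.

Now suppose $h=1$, and let $\Theta$ be the set of $u<\frac d2$. If $u+u'=d+1$ and $u\neq u'$, exactly one of $u$ and $u'$ lies in $\Theta$. The term with $u=u'$ vanishes, because $h=1$. So $E_\omega$ is spanned by vectors $z_a\wedge\bar z_b$ with $a\neq b$. Thus $c=c_\Theta$ is suitable for $(s_+,s_-)=(1,m-1)$.
\end{proof}

The class $c\in H_4(\A;\Z)$ is a sum of decomposable elements, so it is represented by a connected sum of 4-tori mapped to the classifying space of $\A$. This manifold is spin and has signature $0$. Add copies of $S^1\times S^3$ to make its fundamental group map onto $\pi$, and kill the kernel by finitely many spin surgeries along circles. We get a spin manifold $Z$ with $\pi_1(Z)=\pi$ and $\sigma(Z)=0$, whose fundamental class has the same image as $c$ in $H_4(\pi;\Z)$. Write $b_2(Z)=2k$. Since $b_1(Z)=0$, we have $\chi(Z)=2k+2$.

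The group $C$ being finite, restriction to $\A$ identifies the cohomology of $\pi$ with coefficients in the $\CC_\xi$ with the eigenspaces of $t$ in $H^*(\A;\CC)$. With coefficients in $\CC_\omega$, the Betti numbers of $Z$ in degrees $0,1,3,4$ are therefore $0,h,h,0$. So $H_2(Z;\CC_\omega)$ has dimension $2(k+h+1)$. Its signature is $\sigma(Z)=0$, by the $G$-signature theorem for the free action of $C$ on the $d$-fold covering. Hence both its indices are $k+h+1$.

For any coefficient module $N$, there is the Hopf exact sequence
$$N\otimes_R\pi_2(Z)\longrightarrow H_2(Z;N)\longrightarrow H_2(\pi;N)\longrightarrow0.$$
For $N=\CC_\omega$, it shows that the spherical classes form the orthogonal complement of the Poincar\'e duals of the cohomology classes coming from $\pi$. On the latter, the intersection form is given by $q_c$, so it is negative definite. This proves (1.).

Now take $N=\Z$. By Lemma \ref{lemmaH2}, $H_2(\pi;\Z)$ is free of rank $m$. So $T$ is the orthogonal complement, in the unimodular lattice $H_2(Z;\Z)/torsion$, of the sublattice dual to $\mathrm{Hom}(H_2(\pi;\Z),\Z)$. This sublattice has rank $m$ and indices $(s_+,s_-)$, and (2.) follows.
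\end{proof}

  \subsection{Proof of Theorem \ref{threal}}

We will use the following known results.

\begin{theorem}[Freedman, see {\cite[Chapters 5 and 10]{FQ}} and \cite{PRT}] \label{thF}
\
\begin{enumerate}
 \item Let $W$ be a compact connected 4-manifold with polycyclic fundamental group. If $\pi_2(W)$ contains a hyperbolic family of $2r$ classes, represented by framed immersed spheres with vanishing self-intersection invariants, then $W\cong W_0\,\sharp\,r(S^2\times S^2)$ for some $W_0$.
 \item If two closed simply connected 4-manifolds have the same Kirby--Siebenmann invariant, any isometry between their intersection forms is induced by a homeomorphism.
\end{enumerate}
\end{theorem}

If $\pi_1(W)$ has no element of order 2, every hyperbolic family is represented as in (1.). Indeed, for an immersed sphere $a$ with self-intersection invariant $\mu(a)$ and normal Euler number $e(a)$, we have $\lambda(a,a)=\mu(a)+\overline{\mu(a)}+e(a)$. If $\lambda(a,a)=0$, then $\mu(a)$ is the integer $-e(a)/2$, and both vanish after adding local double points.

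\begin{theorem}[Nikulin {\cite[Corollary 1.13.5]{Nik}}, Wall \cite{Wall}] \label{thNW}
\
\begin{enumerate}
 \item An even indefinite lattice $S$ of rank at least $\ell(S)+3$ has a hyperbolic plane as an orthogonal summand.
 \item In a unimodular lattice whose two indices are at least 2, two primitive vectors with the same square, both ordinary or both characteristic, are related by an isometry.
\end{enumerate}
\end{theorem}

Let $X$, $x=dy$ and $g$ be as in Theorem \ref{threal}. Reversing the orientation of $X$ if necessary, we suppose $y^2>0$. Under either condition of the theorem, we can choose $(s_+,s_-)$ in Proposition \ref{propZ} such that
\begin{equation} \label{eqb}
b^+\geq s_++2,\qquad b^-\geq s_-+1,\qquad b_2\geq2m+7.
\end{equation}
Indeed, if $b^+\geq m+4$, take $(m-1,1)$. Otherwise we have $h=1$ and $b^-\geq m+4$, and we take $(1,m-1)$.

Let $Z$ be the corresponding manifold, fixed once for each choice of $(s_+,s_-)$. Set $F=\pi_2(Z)$ and $r=k+h+1$. Define $c(d,h)$ as the largest of the integers $n$ given by Proposition \ref{prophyp} for these one or two values of $r$.

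Set $X_1=X\,\sharp\,h(S^2\times S^2)$. When $x$ is viewed in $X_1$, the number $G(x)$ decreases by $h$. By Theorem \ref{thLW}, $x$ is represented in $X_1$ by a simple surface $\Sigma$ of genus $g$. Let $W$ be its exterior, and set $L=\pi_2(W)$.

\begin{lemma} \label{lemmafamily}
The module $(R\otimes_\Lambda L)\oplus F$ contains a hyperbolic family of $2r$ vectors.
\end{lemma}
\begin{proof}
In view of Lemma \ref{lemmasimple} and Proposition \ref{propZ}, we only have to check Condition (2.) of Proposition \ref{prophyp}. Modulo $I$, the form $\lambda$ is the usual intersection form. The group $L\oplus F$ maps onto the lattice $y^\perp\oplus T$, where $y^\perp\subset H_2(X_1;\Z)$. Let $S$ be the sublattice of the vectors of even square. It has index at most 2, and $y^\perp$ has a cyclic discriminant group, so $\ell(S)\leq m+3$.

The indices of $S$ are $r+b^+-2-s_+$ and $r+b^--1-s_-$. By (\ref{eqb}), both are at least $r$, and
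$$\mathrm{rank}(S)-2(r-1)=b_2-1-m\geq\ell(S)+3.$$
Splitting off a hyperbolic plane does not change the discriminant group. So Theorem \ref{thNW} (1.) can be applied $r$ times.
\end{proof}

We now change the group of $\Sigma$ by surgery. Form $W\sharp Z\subset X_1\sharp Z$, the connected sum being performed in a small chart of $X_1$ centered on $\Sigma$. Let $\gamma\subset W\sharp Z$ be a band sum of a meridian of $\Sigma$ in this chart and of a circle $\gamma_0\subset Z$ representing $t^{-1}$. Surgery along $\gamma$ transforms $W\sharp Z$ into a manifold $W'$, and $X_1\sharp Z$ into a manifold $X'$. The surface $\Sigma$ lies in $X'$, with exterior $W'$. The group $\pi_1(W')$ is obtained from $C*\pi$ by identifying the meridian with $t\in\pi$, so it is $\pi$.

In $X_1\sharp Z$, the circle $\gamma$ is isotopic to $\gamma_0$. Hence $X'=X_1\sharp Z'$, where $Z'$ is obtained from $Z$ by surgery along $\gamma_0$. The manifold $Z'$ is smooth, and it is simply connected because $t$ normally generates $\pi$. We have $\sigma(Z')=0$ and $b_2(Z')=2k+2$. The class $x'$ of $\Sigma$ in $X'$ has the same square as $x$. Its component in $H_2(X_1;\Z)$ is $x$, and its divisibility is $d$ because $H_1(W';\Z)=C$.

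It remains to choose the framing of $\gamma$. If $x$ is ordinary, choose it so that $Z'$ is spin. Then the forms of $X'$ and $X$ have the same parity, and $x'$ is ordinary. If $x$ is characteristic, then the form of $X$ is odd, since $x\not\equiv0\bmod2$, and so is the form of $X'$. In this case $W\sharp Z$ is spin, and we choose the framing so that $W'$ is spin. The non-zero class $w_2(X')$ then vanishes on $W'$, so it is dual to $\Sigma$, and $x'$ is characteristic.

The vectors given by Lemma \ref{lemmafamily} are $R$-linear combinations of finitely many spheres in $W$ and in $Z$. By general position, these spheres avoid the balls of the connected sum and the circle $\gamma$. They define elements of $\pi_2(W')$ with the same equivariant intersection numbers. So the same combinations form a hyperbolic family in $\pi_2(W')$. By Theorem \ref{thF} (1.), we have $W'\cong W_0\,\sharp\,r(S^2\times S^2)$. Glue the tubular neighborhood of $\Sigma$ back to $W_0$. We get a closed manifold $X_0$ containing $\Sigma$, with group $\pi$, such that
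$$X_0\,\sharp\,r(S^2\times S^2)\cong X\,\sharp\,h(S^2\times S^2)\,\sharp\,Z'.$$

Thus $X_0$ is simply connected. Since $2r=2h+b_2(Z')$, it has the same second Betti number as $X$. It also has the same signature, parity and Kirby--Siebenmann invariant. The forms of $X_0$ and $X$ are indefinite, so they are isometric. The class of $\Sigma$ in $X_0$ is $dy_0$, with $y_0$ primitive and $y_0^2=y^2$, and $y_0$ is characteristic if and only if $y$ is. By Theorem \ref{thNW} (2.), some isometry sends $y_0$ to $y$. By Theorem \ref{thF} (2.), it is induced by a homeomorphism $X_0\to X$. The image of $\Sigma$ is the required surface.\hfill$\diamond$

  \subsection{Proof of Theorem \ref{thmain} and of the corollaries}

For the $K3$ surface, we have $b^+=3$, $b^-=19$ and $b_2=22\geq\varphi(15)+7$. If $y^2>0$, then $G(15y)=56y^2-3$. So Corollary \ref{corK3} follows from Theorem \ref{thLW} and from Theorem \ref{threal} with $h=1$.

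For Corollary \ref{corsphere}, take a large integer $q$, and let $X$ be the connected sum of $\frac{d^2-1}2q-h$ copies of $S^2\times S^2$. Let $y$ be the class $(1,q)$ in the first copy. It is primitive and ordinary, with $y^2=2q$, and $G(dy)=h$. By Theorem \ref{thLW}, the minimal genus of a simple surface representing $dy$ is $h$. For $q$ large enough, Theorem \ref{threal} applies with $g=0$.

In Theorem \ref{thmain}, Condition (3.) implies (1.) by Theorem \ref{thLW}, and (1.) clearly implies (2.). Corollary \ref{corsphere} shows that (2.) implies (3.).\hfill$\diamond$

\paragraph{Remark}
For surfaces with group $\pi$, a lower bound for $b_2$ of the order of $h^2\varphi(d)$ is necessary. Indeed, a meridian normally generates $\pi$, so it is conjugate to a generator of $C$, whose centralizer is $C$. If $W$ is the exterior, the image of $\pi_1(\partial W)$ in $\pi$ is therefore cyclic, and $H_2(\partial W;\Z)$ maps to zero in $H_2(\pi;\Z)$. Hence the surjection $H_2(W;\Z)\to H_2(\pi;\Z)$ factors through $x^\perp$, and Lemma \ref{lemmaH2} gives $b_2\geq\frac12h^2\varphi(d)+1$. In particular, these groups do not occur in $\CC P^2$. We do not know whether every surface in $\CC P^2$ representing $x$ has genus at least $G(x)$.

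\end{document}
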